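\documentclass[12pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\S{\mathbb S}
\newcommand\G{\Gamma}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\V{\mathcal V}
\newcommand\Fc{\mathcal F}
\newcommand\pr{\mathsf p}
\newcommand\psl{\mathrm{PSL}(2,\R)}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\dist{dist}

\title[Lebesgue measure of Lagrange and Markov spectra]{The Lebesgue measure of Lagrange and Markov spectra of Fuchsian groups with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

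\begin{document}
\begin{abstract}
We determine where the Lagrange and Markov spectra of a finite covolume Fuchsian group with a cusp begin to have positive Lebesgue measure. The part of either spectrum below $t$ has positive measure if and only if the points with Lagrange value less than $t$ form a set of Hausdorff dimension greater than $1/2$. For the classical spectra the transition occurs at $3.334384\ldots$. We also show that $C(2)+C(2)$ has positive measure, where $C(2)$ is the set of continued fractions with partial quotients $1$ and $2$. The proof uses the rectangular structure of the attractor of a boundary map to reduce the problem to differences of limit sets of Schottky semigroups.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\G<\psl$ be a Fuchsian group of finite covolume with at least one cusp, acting on the upper half-plane and on its boundary $\S=\R P^1$. We consider nonzero vectors $v=(v_1,v_2)\in\R^2$ up to sign and write $[v]=v_1/v_2\in\S$. Fix a nonempty finite union $\V$ of $\G$-orbits of vectors $v$ for which $[v]$ is a cusp, that is, a parabolic fixed point of $\G$. For distinct $u,w\in\S$ put
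\[
h_v(u,w)=\frac{|u-w|}{|v_1-uv_2|\,|v_1-wv_2|}\in(0,\infty],
\]
taking a limit when $u$ or $w$ is $\infty$. The \emph{Markov value} of the geodesic from $u$ to $w$, and the \emph{Lagrange value} of a point $w$ that is not a cusp, are
\[
m(u,w)=\sup_{v\in\V}h_v(u,w),\qquad \ell(w)=\limsup_{v\in\V,\ [v]\to w}h_v(u,w).
\]
The second does not depend on $u\ne w$, and for $u=\infty$ it is the upper limit of $1/|v_2(v_1-wv_2)|$. The finite values of $m$ form the \emph{Markov spectrum} $M$, and those of $\ell$ form the \emph{Lagrange spectrum} $L$. We set
\[
D(t)=\dim_H\{w:\ell(w)<t\}.
\]
The classical spectra arise when $\G=\mathrm{PSL}(2,\Z)$ and $\V$ is the set of primitive integer vectors. A single orbit $\V$ gives the spectra at one cusp of a hyperbolic orbifold~\cite{SS,AMU}. The holonomy vectors of saddle connections give, up to normalization, the spectra of a Veech surface~\cite{HMU}.

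The classical spectra are discrete below $3$ by Markov's theorem, and they contain a half-line by Hall's~\cite{Hall47}. It is an old problem to find where they cease to have measure zero; see~\cite[Chapter~6]{CF}. Hall~\cite{Hall71} showed that the part below $\sqrt{10}$ is null, and computations of Bumby~\cite{Bumby} suggested a transition near $3.3344$. In 2018, Moreira~\cite{Moreira} proved that the parts of $L$ and $M$ below $t$ have Hausdorff dimension $\min\{1,2D(t)\}$. Matheus, Moreira, Pollicott and Vytnova~\cite{MMPV} then showed that this dimension reaches $1$ at $3.334384\ldots$. These results concern dimension only. To our knowledge, it has remained open whether the measure is positive even below $\sqrt{12}=3.4641\ldots$. The same is true of the closely related set $C(2)+C(2)$, where $C(2)$ consists of the numbers $[0;a_1,a_2,\dots]$ with all $a_i\in\{1,2\}$.

For other Fuchsian groups, Schmidt and Sheingorn~\cite{SS} and Artigiani, Marchese and Ulcigrai~\cite{AMU} found half-lines in the spectra. Lima and Moreira~\cite{LM} proved that the dynamical spectra of typical conservative horseshoes pass directly from dimension less than $1$ to nonempty interior. Their proof rests on the perturbation method of Moreira and Yoccoz~\cite{MY}, and so it does not apply to a given group.

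In this paper we settle the question of measure for every $\G$ and $\V$.

\medskip\noindent\textbf{Main Theorem.} {\it
Let $\G$ be a Fuchsian group of finite covolume with at least one cusp, and let $\V$ be as above. For every $t>0$ the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $D(t)>1/2$,
\item $L\cap(0,t)$ has positive Lebesgue measure,
\item $M\cap(0,t)$ has positive Lebesgue measure.
\end{enumerate}}
\smallskip

The theorem includes the critical case $D(t)=1/2$. It does not produce intervals: the expectation that $L$ has interior points immediately after the transition (see~\cite{LMMR}) is not proved here.

Our starting point is the reduction theory of Abrams, Katok and Ugarcovici~\cite{AKU}. From a fundamental polygon adapted to the free product structure of $\G$, they obtain a boundary map with a finite Markov partition whose natural extension has an attractor made of finitely many rectangles. Inside a rectangle the two endpoints of a geodesic vary independently. This turns pieces of the spectra into arithmetic differences of Cantor sets.

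We prove the main theorem in two steps:
\begin{enumerate}
\item We study differences of Cantor sets generated by M\"obius transformations. They have positive measure when the dimensions add up to more than $1$ (Theorem~\ref{thm:sum}), and measure zero when both dimensions are at most $1/2$ (Theorem~\ref{thm:null}).
\item We use the boundary map to show that the spectra below $t$ either contain a set of the first type or are covered by countably many sets of the second.
\end{enumerate}

Step~(1) rests on the following observation. A small piece of a product of two such Cantor sets projects to the line much as the whole product does, but at another angle. Nonlinearity spreads these angles out, so an average over pieces can replace the average over directions in Marstrand's projection theorem. Averaging over pieces was used to compute dimensions by Hochman and Shmerkin~\cite{HS}. We apply it to $L^1$ norms of Littlewood--Paley projections, which appear in the work of Lindenstrauss and Varj\'u~\cite{LV} on absolute continuity. The spreading of angles is an elementary and weak form of the cancellation estimates of Dolgopyat~\cite{Dolgopyat}; see~\cite{Naud,Li,ARW} for stronger versions. In step~(2), our way of producing Lagrange values follows Moreira and Roma\~na~\cite{MR}.

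\medskip
The paper is organized as follows. In Section~\ref{sec:boundary} we describe the boundary map and express the spectra in terms of it. In Section~\ref{sec:schottky} we introduce Schottky systems and study their derivatives. Sections~\ref{sec:sum} and~\ref{sec:null} contain the two halves of step~(1). In Section~\ref{sec:main} we prove the main theorem, and in Section~\ref{sec:classical} we apply it to the classical spectra.

Throughout, $|X|$ is the Lebesgue measure of $X\subset\R$, $|a|$ is the length of a word $a$, and $\|g\|$ is the operator norm of $g\in\psl$. The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants.

\section{Boundary maps and the spectra}\label{sec:boundary}

\subsection{The attractor}
A subgroup of finite index has the same cusps as $\G$, and $\V$ is a finite union of its orbits. We may therefore assume that $\G$ is torsion-free. The fundamental polygon $\Fc$ of~\cite[Section~3.2]{AKU} then has only ideal vertices, and its side pairings generate $\G$ freely. (In this case the coding below is also that of Bowen and Series~\cite{BS}.) Let $S$ consist of the side pairings and their inverses. The tiles $\gamma\Fc$, $\gamma\in\G$, are arranged like the vertices of the Cayley tree of $(\G,S)$.

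For $s\in S$, let $J_s\subset\S$ be the closed arc cut off from $\Fc$ by the side $\Fc\cap s\Fc$. The boundary map acts on $J_s$ by $s^{-1}$, and these arcs form a Markov partition for it. For a reduced word $a=s_1\cdots s_n$ put $J_a=s_1\cdots s_{n-1}J_{s_n}$. We use the following properties:
\begin{itemize}
\item $J_{ab}=aJ_b\subset J_a$ whenever $ab$ is reduced;
\item the arcs $J_a$ with $|a|=n$ cover $\S$ and have disjoint interiors, and their diameters tend to $0$ uniformly as $n\to\infty$;
\item the endpoints of these arcs are cusps, and every cusp is such an endpoint for all large $n$.
\end{itemize}

Let $\Sigma$ be the compact space of reduced sequences $x=(x_n)_{n\in\Z}$ in $S$, with shift $\sigma$. Define $x^*\in\Sigma$ by $x^*_n=x_{-1-n}^{-1}$, and define continuous maps $u,w:\Sigma\to\S$ by
\[
\{w(x)\}=\bigcap_{n\ge0}J_{x_0\cdots x_n},\qquad u(x)=w(x^*).
\]
The image of $(u,w)$ is the union of the rectangles $J_{s'}\times J_s$ with $s'\ne s$. Off the diagonal, this is the attractor of the natural extension of the boundary map. Note that $w(x)$ depends only on the future of $x$, and $u(x)$ only on its past.

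Put $g_0=1$ and $g_{n+1}=g_nx_n$ for $n\in\Z$. Then
\begin{equation}\label{eq:shift}
u(\sigma^nx)=g_n^{-1}u(x),\qquad w(\sigma^nx)=g_n^{-1}w(x).
\end{equation}
If $u(x)\ne w(x)$, the geodesic joining them lies in the convex set $\bigcup_ng_n\Fc$. Every pair of distinct points of $\S$ is $\G$-equivalent to a pair $(u(x),w(x))$, since two distinct ends of the Cayley tree are joined by a line.

\subsection{The height function}
For $g\in\psl$ we have $h_{gv}(gu,gw)=h_v(u,w)$. In particular,
\begin{equation}\label{eq:difference}
h_v(u,w)=|gu-gw|\qquad\text{if }gv=(1,0).
\end{equation}
Thus $h_v(u,w)\ge\eps$ if and only if the geodesic from $u$ to $w$ meets the horoball
\[
B_v(\eps)=\{z:\operatorname{Im}z\ge\tfrac\eps2|v_1-zv_2|^2\}.
\]
We extend $h_v$ to the diagonal by $h_v(w,w)=0$ if $w\ne[v]$ and $h_v([v],[v])=\infty$.

Two standard facts about cusps will be needed. First, for each $\eps>0$ the polygon $\Fc$ meets only finitely many horoballs $B_v(\eps)$ with $v\in\V$. Second, there is a compact subset of the quotient surface that meets every complete geodesic, and to which every ray not ending at a cusp returns at arbitrarily large times. By the second fact there is $\eps_0>0$ such that all Markov and Lagrange values exceed $\eps_0$. By the first, the set
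\[
\V_0=\{v\in\V:B_v(\eps_0)\cap\Fc\ne\emptyset\}
\]
is finite. We define the \emph{height function} $H:\Sigma\to[0,\infty]$ by
\[
H(x)=\max_{v\in\V_0}h_v(u(x),w(x)),\qquad\text{and put}\qquad m(x)=\sup_{n\in\Z}H(\sigma^nx).
\]
Observe that $H(x^*)=H(x)$ and $m(x^*)=m(x)$.

\begin{prop}\label{prop:height}
The function $H$ is continuous. If $u(x)\ne w(x)$, then $m(u(x),w(x))=m(x)$. If $w(x)$ is not a cusp, then
\[
\ell(w(x))=\limsup_{n\to+\infty}H(\sigma^nx).
\]
\end{prop}

\begin{proof}
By~\eqref{eq:difference}, $h_v$ is continuous except at $([v],[v])$. Suppose that $u(x)=w(x)$. This point lies in both $J_{x_0}$ and $J_{x_{-1}^{-1}}$, so it is an endpoint of both, and it is a vertex of every tile $g_n\Fc$. If it equals $[v]$, move $v$ to $(1,0)$. The tiles then form a bi-infinite row with vertical common sides. If $y$ agrees with $x$ on $[-n,n]$, its endpoints are separated by about $2n$ of these tiles or lie at $\infty$. Hence $h_v(u(y),w(y))\ge cn$, which proves continuity.

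Write $u=u(x)$ and $w=w(x)$, and assume $u\ne w$. By~\eqref{eq:shift}, $H(\sigma^nx)$ is the maximum of $h_v(u,w)$ over $v\in g_n\V_0$. If $h_v(u,w)\ge\eps_0$, then $B_v(\eps_0)$ meets some tile $g_n\Fc$, so $v\in g_n\V_0$. This gives the formula for $m$.

For $v\in\V_0$ the point $[v]$ is a vertex of a fixed tile. Hence $g_n[v]$ tends to $w$ as $n\to+\infty$, and to $u$ as $n\to-\infty$. Suppose that $w$ is not a cusp and $v_k\in g_{n_k}\V_0$. Then $[v_k]\to w$ if and only if $n_k\to+\infty$. This gives the formula for $\ell$.
\end{proof}

Passing to a limit of shifts, we see that every $z\in L\cup M$ has the form
\begin{equation}\label{eq:attained}
z=H(y)=m(y)\qquad\text{for some }y\in\Sigma.
\end{equation}
Since $0<z<\infty$, the endpoints of $y$ are distinct. In particular $L\subset M$.

\section{Schottky systems}\label{sec:schottky}

\subsection{Limit sets}
\begin{defn}\label{def:schottky}
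A finite set $\A\subset\psl$ with at least two elements is a \emph{Schottky system} if there are closed arcs $I^+,I^-\subset\S$ with disjoint interiors such that
\begin{enumerate}
\item the arcs $fI^+$, $f\in\A$, are pairwise disjoint and lie in the interior of $I^+$;
\item the arcs $f^{-1}I^-$, $f\in\A$, are pairwise disjoint and lie in the interior of $I^-$.
\end{enumerate}
We call $I^+$ the \emph{forward arc}. The \emph{limit set} is $K(\A)=\bigcap_n\bigcup_{|a|=n}aI^+$, where $a$ runs over words in $\A$.
\end{defn}

The set $\A^{-1}$ is a Schottky system with forward arc $I^-$. Conjugates of $\A$, the set of words of a fixed length in $\A$, and subsets of $\A$ with at least two elements are Schottky systems too.

Suppose that $I=I^+$ lies in $\R$. The elements of $\A$ strictly contract the hyperbolic metric of an interval slightly larger than $I$. Hence there is $\lambda<1$ such that, for every word $a$ and all $x\in I$,
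\begin{equation}\label{eq:distortion}
a'(x)\asymp|aI|\asymp\|a\|^{-2}\le C\lambda^{|a|},\qquad |a''(x)|\le Ca'(x).
\end{equation}
By Bowen's formula (see~\cite{MU}), $\dim_HK(\A)$ is the critical exponent $\delta(\A)$ of the series $\sum_a\|a\|^{-2s}$, taken over all words. Since $\|a^{-1}\|=\|a\|$ and $\|ab\|\le\|a\|\|b\|$, we have
\begin{equation}\label{eq:exponent}
\delta(\A^{-1})=\delta(\A),\qquad\text{and}\qquad \delta(\A)>\tfrac12\ \text{ if }\ \sum_{f\in\A}\|f\|^{-1}>1.
\end{equation}

\subsection{Distribution of derivatives}
Put $\tau(a,x)=-\log a'(x)$, so that $\tau(ab,x)=\tau(a,bx)+\tau(b,x)$. By~\eqref{eq:distortion}, the functions $\tau(a,\cdot)$ are uniformly Lipschitz on $I$. Fix positive weights $\pr_f$, $f\in\A$, with sum $1$. For a word $a$, let $\pr_a$ be the product of the weights of its letters.

\begin{prop}\label{prop:spread}
Let $\A$ be a Schottky system with forward arc $I\subset\R$, and let $a$ be a random word of length $n$ with law $\pr$. For every $\zeta_0>0$ there are $c,C>0$ such that, for all $n$ and all $x\in I$,
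\begin{equation}\label{eq:char}
\big|\E\,e^{i\zeta\tau(a,x)}\big|\le Ce^{-c\sqrt n}\qquad\text{for }\zeta_0\le|\zeta|\le e^{c\sqrt n}.
\end{equation}
Consequently:
\begin{enumerate}[label=(\roman*)]
\item there are $c,C>0$ such that $\mathbb P(\tau(a,x)\in J)\le C|J|$ for all $n$, all $x\in I$ and all intervals $J$ with $|J|\ge e^{-c\sqrt n}$;
\item for $x\in I$ and $T>0$, the numbers $\tau(a,x)$, where $a$ runs over all words, are dense modulo $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix distinct $f_1,f_2\in\A$ and a point $x_0\in I$. For a word $\omega$ put
\[
\Delta_\omega(z)=\tau(\omega f_1,z)-\tau(\omega f_2,z),\qquad z\in I.
\]

We first show that $|\Delta_\omega'|\asymp1$ on $I$ for all sufficiently long $\omega$. We have
\[
\Delta_\omega'(z)=\frac2{z-P_1}-\frac2{z-P_2},\qquad\text{where }P_i=f_i^{-1}\omega^{-1}(\infty).
\]
Each $f^{-1}$, $f\in\A$, maps the closure of $\S\setminus I$ into its interior. The image of this arc under $\omega^{-1}$ is therefore short when $\omega$ is long. It contains $\omega^{-1}(\infty)$ and a point of $K(\A^{-1})$, which is a compact subset of the interior of $I^-$. Hence $\omega^{-1}(\infty)\in I^-$, and $P_i\in f_i^{-1}I^-$. These two compact arcs are disjoint from each other and from $I$, and the claim follows.

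Next let $|\zeta|\ge\zeta_0$, and let $\omega'$ be a random word of length $d\ge C\log(2+|\zeta|)$. We claim that, for every sufficiently long $\omega$,
\begin{equation}\label{eq:oneswap}
\mathbb P\big(\dist(\zeta\Delta_\omega(\omega'x_0),2\pi\Z)\ge c\big)\ge\min(\pr_{f_1},\pr_{f_2}).
\end{equation}
Choose $\eps>0$ so small that $\zeta\Delta_\omega$ varies by at most $1$ on any subinterval of $I$ of length at most $\eps/|\zeta|$. Let $\alpha$ be the shortest prefix of $\omega'$, possibly empty, with $|\alpha I|\le\eps/|\zeta|$. Then $|\alpha|<d$ and $|\alpha I|\ge c/|\zeta|$. By~\eqref{eq:distortion}, the intervals $\alpha f_1I$ and $\alpha f_2I$ are at distance at least $c/|\zeta|$. So any value of $\zeta\Delta_\omega$ on the first differs from any value on the second by an amount in $[c',1]$, with $c'>0$ fixed. On at least one of the two intervals, $\zeta\Delta_\omega$ therefore stays at distance at least $c'/2$ from $2\pi\Z$. Conditioning on $\alpha$ proves~\eqref{eq:oneswap}.

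Define
\[
\chi(\omega,\omega')=\Big|\sum_{f\in\A}\pr_f\,e^{i\zeta\tau(\omega f,\,\omega'x_0)}\Big|\le1.
\]
On the event in~\eqref{eq:oneswap}, the terms with $f=f_1$ and $f=f_2$ partially cancel. Hence the mean of $\chi(\omega,\omega')$ over $\omega'$ is at most $1-c$, for every sufficiently long $\omega$.

Now let $n$ be large, $d=\lfloor\sqrt n\rfloor$ and $k=\lfloor d/2\rfloor$. Write
\[
a=\omega_0e_1\omega_1e_2\cdots e_k\omega_k,
\]
where the $e_j$ are letters, $|\omega_j|=d$ for $j\ge1$, and $|\omega_0|\ge d$. The point $\omega_je_{j+1}\cdots\omega_k(x)$ lies within $C\lambda^d$ of $\omega_jx_0$, so
\[
\tau(a,x)=\tau(\omega_k,x)+\sum_{j=1}^k\tau(\omega_{j-1}e_j,\omega_jx_0)+O(k\lambda^d).
\]
Given all the $\omega_j$, the terms of the sum are independent. Therefore
\[
\big|\E\,e^{i\zeta\tau(a,x)}\big|\le\E\prod_{j=1}^k\chi(\omega_{j-1},\omega_j)+C|\zeta|k\lambda^d\le(1-c)^k+C|\zeta|k\lambda^d,
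\]
where we averaged over $\omega_k,\omega_{k-1},\dots,\omega_1$ in this order. If the constant $c$ in~\eqref{eq:char} is small enough, then the requirement $d\ge C\log(2+|\zeta|)$ holds and~\eqref{eq:char} follows.

Esseen's inequality~\cite{Esseen} states that $\mathbb P(X\in J)\le C|J|\int_{|\zeta|\le1/|J|}|\E\,e^{i\zeta X}|\,d\zeta$ for any real random variable $X$. With $\zeta_0=1$, this gives~(i). Weyl's criterion with $\zeta_0=2\pi/T$ gives~(ii).
\end{proof}

\section{Sums of positive measure}\label{sec:sum}

\begin{thm}\label{thm:sum}
Let $\A$ and $\B$ be Schottky systems whose forward arcs lie in $\R$. If $\delta(\A)+\delta(\B)>1$, then $K(\A)+K(\B)$ and $K(\A)-K(\B)$ have positive Lebesgue measure.
\end{thm}

We use the following standard estimate. If a signed measure $\vartheta$ has total variation at most $C$ and satisfies $|\vartheta|(J)\le C|J|^s$ for all intervals $J$, then for $Q\ge1$
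\begin{equation}\label{eq:energy}
\int_{-Q}^Q|\widehat\vartheta(\eta)|^2\,d\eta\le CQ\iint e^{-Q^2(x-y)^2/4}\,d|\vartheta|(x)\,d|\vartheta|(y)\le CQ^{1-s}.
\end{equation}
Here $\widehat\vartheta(\eta)=\int e^{-i\eta x}\,d\vartheta(x)$, and the first inequality is obtained by inserting the weight $e^{-\eta^2/Q^2}$.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
The set $-K(\B)$ is the limit set of the conjugate of $\B$ by $x\mapsto-x$, so it is enough to treat the sum. We will put probability measures $\mu$ and $\mu'$ on the two limit sets and show that $\nu=\mu*\mu'$ is absolutely continuous.

\medskip\noindent\textbf{The measures.}
Choose $0<s<\delta(\A)$ and $0<s'<\delta(\B)$ with $s+s'>1$. By~\eqref{eq:distortion} and the definition of $\delta(\A)$, there is $n\ge1$ with $\sum_{|a|=n}\|a\|^{-2s}\ge1$. Replace $\A$ by its words of length $n$, which does not change the limit set. We can then choose positive weights $\pr_f\le\|f\|^{-2s}$ with sum $1$, and $\pr_a\le\|a\|^{-2s}$ for all words $a$. Let $\mu$ be the probability measure on $K(\A)$ with $\mu=\sum_f\pr_f\,f_*\mu$.

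Let $I$ be the forward arc of $\A$ and fix $x_0\in I$. For $0<r<1$, let $W(r)$ be the set of words $a$ with $a'(x_0)\le r$ that have no proper prefix with this property. Then
\begin{equation}\label{eq:stopping}
\mu=\sum_{a\in W(r)}\pr_a\,a_*\mu,\qquad\text{and}\qquad cr\le a'(x_0)\le r\quad\text{for }a\in W(r).
\end{equation}
The intervals $aI$, $a\in W(r)$, are disjoint, have length $\asymp r$, and have $\mu$-measure at most $Cr^s$. Hence $\mu(J)\le C|J|^s$ for all intervals $J$. Define $\pr'$, $\mu'$ and $W'(r)$ in the same way from $\B$ and $s'$.

\medskip\noindent\textbf{Reduction to small pieces.}
Take a Schwartz function $\phi$ with $\widehat\phi=1$ on $[-1,1]$ and $\widehat\phi=0$ outside $[-2,2]$. Put $\phi_R(x)=R\phi(Rx)$ and $\psi_R=\phi_R-\phi_{R/2}$. The transforms $\widehat\psi_R$ are uniformly bounded and supported in $R/2\le|\xi|\le2R$. We will show that
\begin{equation}\label{eq:goal}
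\|\nu*\psi_R\|_{L^1}\le C(\log R)^{-2}\qquad\text{for large }R.
\end{equation}
Summing over $R=2^j$ then shows that $\nu*\phi_{2^j}$ converges in $L^1$. Its weak limit is $\nu$, so $\nu$ is absolutely continuous.

Fix a large $R$ and put
\[
N=\log R,\qquad Q=N^{5/(s+s'-1)},\qquad r=Q/R.
\]
Let $\vartheta$ be a probability measure supported on an interval of length at most $Cr$. The $L^1$ norm of $\vartheta*\psi_R$ outside the $r$-neighborhood of this interval is at most $C/Q$. On that neighborhood we use the Cauchy--Schwarz inequality and Plancherel's theorem, and obtain
\[
\|\vartheta*\psi_R\|_{L^1}\le C\Big(r\int_{R/2\le|\xi|\le2R}|\widehat\vartheta(\xi)|^2\,d\xi\Big)^{1/2}+\frac CQ.
\]
Apply this to $\vartheta=(a_*\mu)*(b_*\mu')$ with $a\in W(r)$ and $b\in W'(r)$. By~\eqref{eq:stopping}, the triangle inequality and the concavity of the square root,
\begin{equation}\label{eq:pieces}
\|\nu*\psi_R\|_{L^1}\le C\Big(r\int_{R/2\le|\xi|\le2R}\Phi(\xi)\Psi(\xi)\,d\xi\Big)^{1/2}+\frac CQ,
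\end{equation}
where
\[
\Phi(\xi)=\sum_{a\in W(r)}\pr_a|\widehat{a_*\mu}(\xi)|^2,\qquad\Psi(\xi)=\sum_{b\in W'(r)}\pr'_b|\widehat{b_*\mu'}(\xi)|^2.
\]
After rescaling by $1/r$, each $b_*\mu'$ is a uniformly bi-Lipschitz image of $\mu'$. So~\eqref{eq:energy} gives
\begin{equation}\label{eq:Psi}
r\int_{|\xi|\le2R}\Psi(\xi)\,d\xi\le CQ^{1-s'}.
\end{equation}

\medskip\noindent\textbf{Averaging over the pieces.}
We claim that
\begin{equation}\label{eq:Phi}
\Phi(\xi)\le CNQ^{-s}\qquad\text{for every }\xi\text{ with }R/2\le|\xi|\le2R.
\end{equation}
Let $k$ be the least integer with $\lambda^k\le Q^{-2}$, so that $k=O(\log N)$. Words in $W(r)$ have length $\asymp N$. Write each of them as $a=\alpha\beta$ with $|\beta|=k$; then $cN\le|\alpha|\le CN$.

Let $\mu_\beta$ be the image of $\mu$ under $y\mapsto(\beta y-\beta x_0)/\beta'(x_0)$. These measures are supported in a fixed interval and satisfy $\mu_\beta(J)\le C|J|^s$. By Taylor's formula and~\eqref{eq:distortion},
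\[
ay=ax_0+a'(x_0)\frac{\beta y-\beta x_0}{\beta'(x_0)}+O(r\lambda^k),\qquad y\in I.
\]
Since $|\xi|r\lambda^k\le2/Q$, it follows that
\begin{equation}\label{eq:linear}
|\widehat{a_*\mu}(\xi)|\le|\widehat\mu_\beta(\eta_a)|+\frac CQ,\qquad\text{where }\eta_a=|\xi|\,a'(x_0)\in[cQ,2Q].
\end{equation}

Fix $\beta$ and the length $n$ of $\alpha$. We have $\eta_{\alpha\beta}=|\xi|\beta'(x_0)e^{-\tau(\alpha,\beta x_0)}$. Let $U$ be a unit interval that meets $[cQ,2Q]$. The condition $\eta_{\alpha\beta}\in U$ confines $\tau(\alpha,\beta x_0)$ to an interval of length $C/Q$. As $Q$ is a power of $N$ and $n\ge cN$, Proposition~\ref{prop:spread}(i) applies to this interval when $R$ is large. So the words $\alpha$ with $\eta_{\alpha\beta}\in U$ have total weight at most $C/Q$. Summing over the intervals $U$ with integer endpoints, we get
\begin{align*}
\sum_{|\alpha|=n,\ \alpha\beta\in W(r)}\pr_\alpha|\widehat\mu_\beta(\eta_{\alpha\beta})|^2
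&\le\frac CQ\sum_U\sup_U|\widehat\mu_\beta|^2\\
&\le\frac CQ\int_{-3Q}^{3Q}\Big(|\widehat\mu_\beta|^2+\Big|\frac{d\widehat\mu_\beta}{d\eta}\Big|^2\Big)\,d\eta\le CQ^{-s}.
\end{align*}
The last step uses~\eqref{eq:energy} for $\mu_\beta$ and for the signed measure $y\,d\mu_\beta(y)$. Now average over $\beta$ with weights $\pr_\beta$ and sum over the at most $CN$ values of $n$. Together with~\eqref{eq:linear}, this proves~\eqref{eq:Phi}.

Finally, \eqref{eq:pieces}, \eqref{eq:Psi} and~\eqref{eq:Phi} give
\[
\|\nu*\psi_R\|_{L^1}\le C\big(NQ^{1-s-s'}\big)^{1/2}+C/Q\le CN^{-2},
\]
which is~\eqref{eq:goal}.
\end{proof}

\section{Differences of measure zero}\label{sec:null}

\subsection{Graphs of reduced words}\label{sec:graphs}
We return to the group $\G$. A set of reduced words in $S$ of a common length $n+1\ge2$ is the set of edges of a directed graph whose vertices are the reduced words of length $n$. Each edge goes from its prefix to its suffix and is labeled by its first letter.

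If a path from $p$ to $q$ has label $a$, then $aq$ is a reduced word beginning with $p$, so $aJ_q\subset J_p$. The word $aq$ determines the path, and we denote paths by their labels. Distinct paths of the same length starting at $p$ give subarcs of $J_p$ with disjoint interiors. A \emph{loop} at $p$ is a nonempty path from $p$ to $p$.

A \emph{component} is a strongly connected component containing an edge. For a vertex $p$ of a component, let $K_p\subset J_p$ be the set of points coded by the infinite paths that start at $p$ and stay in the component. Let $Z_n(p)$ be the sum of $\|a\|^{-1}$ over the loops $a$ of length $n$ at $p$.

\begin{defn}
A component is \emph{trivial} if it is a single cycle. It is \emph{large} if $\sup_nZ_n(p)=\infty$ for one of its vertices $p$, and \emph{small} if it is neither trivial nor large.
\end{defn}

In a trivial component each $K_p$ is a point and $Z_n(p)\le1$. In a nontrivial component every vertex has at least two first-return loops.

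\begin{prop}\label{prop:loops}
Let $p$ be a vertex of a nontrivial component. There is a loop $\omega$ at $p$ with the following property. For any set $\mathcal C$ of at least two loops at $p$ of the same length, $\{\omega a\omega:a\in\mathcal C\}$ is a Schottky system with $I^+=J_p$ and $I^-=J_s$, where $s$ is the inverse of the last letter of $\omega$. Its limit set contains no cusp.
\end{prop}

\begin{proof}
Multiplying two distinct first-return loops in both orders gives distinct loops $a_1,a_2$ of the same length. The arcs $a_1J_p$ and $a_2J_p$ have disjoint interiors, so one of them misses the initial endpoint of $J_p$ and the other misses the terminal endpoint. Hence $\omega=a_1a_2$ maps $J_p$ into its interior. In particular $\omega$ is hyperbolic and fixes no cusp.

Since $\omega\omega$ is reduced, $\omega^{-1}J_s\subset J_s$. The image lies in the interior, for otherwise $\omega$ would fix an endpoint of $J_s$. The word $p$ begins with the first letter of $\omega$, which is not $s$, so $J_p$ and $J_s$ have disjoint interiors.

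Now $\omega a\omega J_p$ lies in the interior of $J_{\omega ap}\subset J_p$, and $(\omega a\omega)^{-1}J_s$ lies in the interior of $J_{\omega^{-1}a^{-1}s}\subset J_s$. This gives both conditions of Definition~\ref{def:schottky}. A point of the limit set is interior to arcs $J_b$ with $b$ arbitrarily long, so it is not a cusp.
\end{proof}

\begin{prop}\label{prop:small}
In a small component, the sets $K_p$ have a common Hausdorff dimension $\delta\in(0,1/2]$ and are Ahlfors $\delta$-regular. For paths $a$ ending at $q$, the estimates~\eqref{eq:distortion} hold on $J_q$ in any fixed smooth coordinates, and $\mathcal H^\delta(aK_q)\asymp\|a\|^{-2\delta}$.
\end{prop}

\begin{proof}
Let $a$ be a path from $p$ to $q$ that is longer than the number of vertices. We claim that $aJ_q$ lies in the interior of $J_p$. If not, all the nested arcs determined by the initial segments of $a$ share an endpoint. The path contains a simple cycle $b$, based at some vertex $p'$, and $b$ then fixes an endpoint of $J_{p'}$. So $b$ is parabolic.

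Let $e$ be another first-return loop at $p'$. Since $\|eb^j\|\le Cj$, there is $j_0$ with
\[
\Theta:=\sum_{j=1}^{j_0}\|eb^j\|^{-1}>1.
\]
(This is Beardon's argument~\cite{Beardon}.) The products of $n$ of these $j_0$ loops are distinct loops of length at most $Cn$, and the sum of their inverse norms is at least $\Theta^n$. Thus the component is large, a contradiction.

By the claim, the component defines an irreducible, uniformly contracting conformal graph directed system with the open set condition. The distortion estimates, Ahlfors regularity and Bowen's formula are standard for such systems~\cite{MU}. In particular, $\delta$ is the critical exponent of the series of $\|a\|^{-2s}$ over the loops at $p$. The sums $Z_n(p)$ are bounded and $\|a\|$ grows exponentially, so $\delta\le1/2$. Proposition~\ref{prop:loops} gives $\delta>0$.
\end{proof}

\subsection{The critical dimension}
\begin{thm}\label{thm:null}
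Let $p$ and $p'$ be vertices of small components, and let $g,g'\in\psl$ satisfy $gJ_p\subset\R$ and $g'J_{p'}\subset\R$. Then $gK_p-g'K_{p'}$ has Lebesgue measure zero.
\end{thm}

\begin{proof}
Put $E=gK_p\times g'K_{p'}$ and $\pi(x,y)=x-y$. The set $E$ is Ahlfors regular, and its dimension is the sum of the dimensions of the factors. So the theorem is clear unless both dimensions equal $1/2$, which we now assume. Let $\Lambda$ be the restriction of $\mathcal H^1$ to $E$. It is comparable to the product of the measures $\mathcal H^{1/2}$ on the factors. For paths $a$ from $p$ to $q$ and $b$ from $p'$ to $q'$, within the two components, the rectangle
\[
E_{a,b}=gaK_q\times g'bK_{q'}\qquad\text{satisfies}\qquad\Lambda(E_{a,b})\asymp\|a\|^{-1}\|b\|^{-1}.
\]

Suppose that $|\pi E|>0$. Let $F\subset E$ be the Borel set of points that have the smallest first coordinate in their fiber of $\pi$. Since $\pi$ is injective on $F$, the formula $\kappa(X)=|\pi(X\cap F)|$ defines a nonzero Borel measure with $\kappa\le C\Lambda$. Choose $\eps>0$ and a $\Lambda$-density point $z=(z_1,z_2)$ of the set where $d\kappa/d\Lambda>\eps$.

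Take paths $a_n,b_n$ with $z\in E_{a_n,b_n}$ and $\|a_n\|^{-2}\asymp\|b_n\|^{-2}\asymp r_n\to0$. After passing to a subsequence, these paths end at fixed vertices $q,q'$. By bounded distortion, we may also assume that the maps $(ga_n-z_1)/r_n$ and $(g'b_n-z_2)/r_n$ converge uniformly on $J_q$ and $J_{q'}$ to M\"obius transformations without poles there. We use these two limits as coordinates on $J_q$ and $J_{q'}$. In particular, $K=K_q$ and $K'=K_{q'}$ become subsets of $\R$.

Let $\alpha$ and $\beta$ be loops at $q$ and $q'$. The rectangle $E_{a_n\alpha,b_n\beta}$ lies within distance $Cr_n$ of $z$ and has $\Lambda$-measure at least $cr_n\|\alpha\|^{-1}\|\beta\|^{-1}$. Since $z$ is a density point, for large $n$ we have
\[
|\pi E_{a_n\alpha,b_n\beta}|\ge\kappa(E_{a_n\alpha,b_n\beta})\ge\tfrac\eps2\Lambda(E_{a_n\alpha,b_n\beta}).
\]
Lebesgue measure is upper semicontinuous under Hausdorff convergence of compact sets. Dividing by $r_n$ and letting $n\to\infty$, we obtain
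\begin{equation}\label{eq:fat}
|\alpha K-\beta K'|\ge c\,\|\alpha\|^{-1}\|\beta\|^{-1},
\end{equation}
with $c$ independent of $\alpha$ and $\beta$.

By Proposition~\ref{prop:loops} there are Schottky systems $\A$ and $\B$ made of loops at $q$ and $q'$. Choose $f\in\A$ and $e\in\B$. Let $x_0$ and $y_0$ be their attracting fixed points, and let $T=\tau(f,x_0)$ and $T'=\tau(e,y_0)$. The limits
\[
A=\lim_{j\to\infty}\exp(jT)\,(f^jK-x_0),\qquad B=\lim_{k\to\infty}\exp(kT')\,(e^kK'-y_0)
\]
are the images of $K$ and $K'$ under the M\"obius transformations that linearize $f$ and $e$. So they are compact and Ahlfors $\frac12$-regular.

Let $\theta\in\R$. By Proposition~\ref{prop:spread}(ii), for each $j\ge1$ there are a word $\alpha_j$ in $\A$ and an integer $k_j$ such that
\[
|\tau(\alpha_j,x_0)+jT-k_jT'-\theta|<1/j.
\]
Since $\tau$ is bounded below, $k_j\to\infty$. By~\eqref{eq:distortion},
\[
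\exp(k_jT')\,(\alpha_jf^jK-\alpha_jx_0)\longrightarrow\exp(-\theta)A.
\]
Moreover $\|\alpha_jf^j\|^{-2}\asymp\|e^{k_j}\|^{-2}\asymp\exp(-k_jT')$, with constants depending on $\theta$. Apply~\eqref{eq:fat} to $\alpha=\alpha_jf^j$ and $\beta=e^{k_j}$, and use upper semicontinuity again. We conclude that
\[
|\exp(-\theta)A-B|>0\qquad\text{for every }\theta\in\R.
\]

On the other hand, $A\times B$ has finite length and both of its coordinate projections are null, so it is purely unrectifiable. By Besicovitch's projection theorem~\cite[Theorem~18.1]{Mattila}, almost all of its orthogonal projections are null. This is a contradiction.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

Fix $t>0$. For $0<t'<t$, the uniform continuity of $H$ gives $n\ge1$ with the following property: if $x,y\in\Sigma$ agree on $[-n,n]$ and $H(x)\le t'$, then $H(y)<t$. Let $G(t')$ be the graph whose edges are the words $x_{-n}\cdots x_n$ with $H(x)\le t'$. By construction:
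\begin{enumerate}[label=(\alph*)]
\item $H<t$ on the label of every bi-infinite path in $G(t')$;
\item if $H(\sigma^kx)\le t'$ for all large $k$, then a tail of $x$ labels an infinite path in $G(t')$.
\end{enumerate}
We show that statements (i)--(iii) all fail if none of these graphs has a large component, and that they all hold otherwise.

\subsection{No graph has a large component}
Let $Y(t')$ be the union of the $\G$-translates of the sets $K_p$, over all vertices $p$ of components of $G(t')$. By Proposition~\ref{prop:small}, $\dim_HY(t')\le1/2$. An infinite path eventually stays in one component, so the hypothesis of (b) implies that $w(x)\in Y(t')$. By Proposition~\ref{prop:height}, every $w$ with $\ell(w)<t'$ lies in $Y(t')$. Letting $t'$ increase to $t$ along a sequence gives $D(t)\le1/2$.

Let $z\in M$ with $z\le t'$, and take $y$ as in~\eqref{eq:attained}. Since $m(y)=m(y^*)\le t'$, both $w(y)$ and $u(y)$ lie in $Y(t')$. By~\eqref{eq:difference}, $z=|gu(y)-gw(y)|$, where $g$ belongs to a fixed finite set and both terms are finite.

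Subdividing along paths, we can write $gY(t')\cap\R$ as a countable union of points and of sets $g'K_q$, where $q$ lies in a small component and $g'J_q\subset\R$. The difference of any two of these pieces is null, by Theorem~\ref{thm:null} or because one of them is a point. Hence $M\cap(0,t']$ is null for every $t'<t$. Since $L\subset M$, statements (ii) and (iii) fail.

\subsection{Some graph has a large component}
Choose a vertex $p$ with $Z_n(p)$ unbounded, take $\omega$ from Proposition~\ref{prop:loops}, and choose $n$ with $Z_n(p)>3\|\omega\|^2$. Let $\A$ consist of the words $\omega a\omega$, where $a$ is a loop of length $n$ at $p$. Then $\A$ is a Schottky system and $\sum_{f\in\A}\|f\|^{-1}>3$.

Obtain $\B$ from $\A$ by removing the two words $f$ for which $fJ_p$ comes first and last in $J_p$. Each term of the sum is at most $1$, so $\B$ is a Schottky system with $\sum_{f\in\B}\|f\|^{-1}>1$. By~\eqref{eq:exponent},
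\[
\delta(\B)=\delta(\B^{-1})>\tfrac12.
\]

Let $X_\A\subset\Sigma$ be the compact set of all shifts of bi-infinite concatenations of words of $\A$, and let $t_\A$ be the maximum of $H$ on $X_\A$. Define $X_\B$ and $t_\B$ similarly. By (a), $t_\A<t$. Every point of $K(\B)$ has Lagrange value less than $t$, which proves~(i).

\medskip\noindent\textbf{The inequality $t_\B<t_\A$.}
Let $x\in X_\B$ satisfy $H(x)=t_\B$. By~\eqref{eq:difference}, $t_\B=|gu(x)-gw(x)|$, where $g$ corresponds to some $v\in\V_0$ and both terms are finite. Replace one word of $\B$ far in the future of $x$ by either of the two removed words. This gives two sequences in $X_\A$ with the same past as $x$. Their forward endpoints are close to $w(x)$ and lie on opposite sides of it. For one of them $|gu-gw|$ is strictly larger, so $t_\B<t_\A$.

\medskip\noindent\textbf{A rectangle of Markov values.}
Fix $t''\in(t_\B,t_\A)$. Take a long central piece $\gamma$, made of whole words of $\A$, of a sequence at which $H$ attains $t_\A$. If it is long enough, then $m(x)>t''$ for every $x\in\Sigma$ containing $\gamma$. Let $X\subset X_\A$ be the compact set of sequences
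\begin{equation}\label{eq:X}
x=\cdots b_{-2}b_{-1}\,\gamma\,b_0b_1\cdots,\qquad b_i\in\B,
\end{equation}
with $\gamma$ starting at position $0$. By uniform continuity there is $k_0$ such that $H(\sigma^kx)<t''$ for all $x\in X$ and $|k|>k_0$. Therefore there is a finite set $\V'\subset\V$ such that
\[
m(x)=\max_{v\in\V'}h_v(u(x),w(x))\qquad\text{for all }x\in X.
\]

The finitely many closed sets on which this maximum is attained by a given $v$ cover $X$, so one of them has interior. Thus there are $g\in\psl$ and words $\beta_-,\beta_+$ in $\B$ such that
\[
m(x)=|gu(x)-gw(x)|\qquad\text{for all }x=\cdots\beta_-\gamma\beta_+\cdots\in X.
\]
For these $x$, the pair $(u(x),w(x))$ runs over the whole rectangle
\[
\beta_-^{-1}K(\B^{-1})\times\gamma\beta_+K(\B).
\]
Since $m(x)$ is finite, $g$ has no pole on either factor. After lengthening $\beta_\pm$, it has no pole on the arcs $\beta_-^{-1}I^-$ and $\gamma\beta_+I^+$.

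The sets $g\beta_-^{-1}K(\B^{-1})$ and $g\gamma\beta_+K(\B)$ are then limit sets of conjugates of $\B^{-1}$ and $\B$ with forward arcs in $\R$. By Theorem~\ref{thm:sum} their difference has positive measure. Hence the compact set $m(X)\subset(0,t)$ has positive measure.

\medskip\noindent\textbf{These are Lagrange values.}
Let $x$ be as in~\eqref{eq:X} and put $x^{(k)}=b_{-k}\cdots b_{-1}\gamma b_0\cdots b_k$. Choose $y\in X_\A$ with future $x^{(1)}x^{(2)}x^{(3)}\cdots$. Then $w(y)\in K(\A)$ is not a cusp. The limit points of $\sigma^ky$ as $k\to+\infty$ are all the shifts of $x$, together with some points of $X_\B$. Since $m(x)>t_\B$, Proposition~\ref{prop:height} gives $\ell(w(y))=m(x)$.

Thus $m(X)\subset L\cap(0,t)\subset M\cap(0,t)$, which proves (ii) and (iii). \qed

\section{Application to the classical spectra}\label{sec:classical}

In this section $\G=\mathrm{PSL}(2,\Z)$ and $\V$ is the set of primitive integer vectors. Good~\cite{Good} proved that $0.53<\dim_HC(2)<0.54$.

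\begin{thm}\label{thm:classical}
The sets $C(2)+C(2)$ and $L\cap(0,\sqrt{12})$ have positive Lebesgue measure.
\end{thm}

\begin{proof}
Put $\varphi_i(x)=1/(i+x)$ for $i=1,2$, and let $I^+=[\frac13,\frac45]$. The intervals $\varphi_1I^+=[\frac59,\frac34]$ and $\varphi_2I^+=[\frac5{14},\frac37]$ are disjoint and lie in the interior of $I^+$. The map $x\mapsto-1/x$ conjugates $\varphi_i$ to $\varphi_i^{-1}$ and takes $I^+$ to $I^-=[-3,-\frac54]$. So the four maps $\varphi_i\varphi_j$ form a Schottky system with limit set $C(2)$, and Theorem~\ref{thm:sum} gives the first assertion.

It is classical that $\ell\le\sqrt{12}$ on $C(2)$ and that $L$ does not meet $(\sqrt{12},\sqrt{13})$; see~\cite[Chapter~1]{CF}. Hence $D(\sqrt{13})\ge\dim_HC(2)>1/2$, and the main theorem gives the second assertion.
\end{proof}

Let $t_*=\inf\{t:D(t)>1/2\}$. By the main theorem, $M\cap(0,t_*]$ is null, while $L\cap(t_*,t_*+\eps)$ has positive measure for every $\eps>0$. The computer-assisted estimates of~\cite{MMPV} locate the point where the dimension reaches $1$ by proving $D<1/2$ at one value of $t$ and $D>1/2$ at another. The two values agree to six decimal places, and they also enclose $t_*$. Therefore
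\[
t_*=3.334384\ldots.
\]
This numerical value is the only statement in the paper that depends on those computations.

\end{document}
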